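\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\bA}{\mathbb A}\newcommand{\PP}{\mathbb P}\newcommand{\TT}{\mathbb T}
\newcommand{\VV}{\mathbb V}\newcommand{\fm}{\mathfrak m}\newcommand{\fp}{\mathfrak p}
\newcommand{\cA}{\mathcal A}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}\newcommand{\cN}{\mathcal N}\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}\newcommand{\cW}{\mathcal W}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Ig}{\mathrm{Ig}}\newcommand{\Bun}{\mathrm{Bun}}
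\newcommand{\tr}{\operatorname{tr}}\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\Orb}{\operatorname{Orb}}
\newcommand{\Int}{\operatorname{Int}}\newcommand{\HT}{\pi_{\rm HT}}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}

\begin{document}
\title[A Gross--Zagier formula over ramified places]{A Gross--Zagier formula for
unitary Shimura varieties over ramified places}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the arithmetic diagonal cycle on a product of unitary Shimura varieties of signatures $(n-1,1)$ and $(n,1)$, attached to a CM extension $E/F$ with $F\neq\QQ$. For test functions with regular support at the bad places, we prove that its Beilinson--Bloch height is given by the central derivative of a Rankin--Selberg $L$-function, as the arithmetic Gan--Gross--Prasad conjecture predicts. We assume supercuspidality at one split place and exclude one coincidence between local parameters. There is no restriction on $n\geq2$, on the ramification of $E/F$, on the residue characteristics or on the conductors. The main point is that the local heights at the bad places vanish. We prove this with Igusa stacks, without constructing a regular model.
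\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
This paper proves a Gross--Zagier formula for unitary Shimura varieties of any dimension in the presence of bad reduction. Regular integral models, such as the semi-stable models of Zachos and Zhao \cite{ZZ} at ramified places, are built largely in order to compute arithmetic intersection numbers of special cycles. A central prediction about these numbers is the arithmetic Gan--Gross--Prasad conjecture \cite[\S27]{GGP}. Explicit models are tied to particular level subgroups, and each model brings a new local identity to be proved. We show instead that, for suitable test functions, the bad places contribute nothing to the height, whatever the level. We also compute the archimedean contribution. Together with the arithmetic fundamental lemma, this gives the global formula.

\subsection{}\label{setup}
We now fix the data. Let $F\neq\QQ$ be totally real, let $E/F$ be a CM extension with quadratic character $\eta$, and let $n\geq 2$. Let $\Pi=\Pi_n\boxtimes\Pi_{n+1}$ be a conjugate self-dual cuspidal representation of $\GL_n(\bA_E)\times\GL_{n+1}(\bA_E)$ with the infinitesimal character of the trivial representation. It is tempered \cite{Ca}. We assume that $L(s,\Pi)=L(s,\Pi_n\times\Pi_{n+1})$ has sign $-1$.

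The local Gan--Gross--Prasad theorem \cite{BP1} attaches to $\Pi$ totally definite incoherent hermitian spaces $\VV_n\subset\VV_{n+1}=\VV_n\oplus\bA_Ee$ with $(e,e)=1$, hence groups
\[
H=U(\VV_n)\subset G=U(\VV_n)\times U(\VV_{n+1}).
\]
It also gives a representation $\pi=\otimes\pi_v$ of $G(\bA_f)$ with base change $\Pi$, whose relative characters
\[
J_{\pi_v}(f_v)=\mathcal L_v^{-1}\int_{H(F_v)}\tr\big(\pi_v(h)\pi_v(f_v)\big)\,dh
\]
are non-zero. Here $\mathcal L_v$ is the usual quotient of local $L$-factors, so that $J_\pi=\prod_v J_{\pi_v}$ is defined. For a neat level $K\subset G(\bA_f)$ and $K_H=K\cap H(\bA_f)$ we have smooth projective Shimura varieties $Y\to X$ over $E$, of dimensions $n-1$ and $2n-1$. We regard $Y$ as a cycle of codimension $n$.

Let $v$ be a finite place of $F$ with a single place $w$ above it. Let $\phi_m$ be the semisimplified parameter of $\Pi_{m,w}$, a representation of the Weil group of $E_w$. For a representation $\psi$ of this group put $[\psi]=\psi\oplus\psi^{c\vee}$.

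\begin{Definition}\label{exc}
The place $v$ is \emph{exceptional} if there is a unitary discrete series representation of some $\GL_h(E_w)$, with semisimplified parameter $\psi$, such that one of $\phi_n,\phi_{n+1}$ contains $[\psi]$ and the other contains $[\psi^\vee|\cdot|^{1/2}]$.
\end{Definition}

The place $v$ is not exceptional in any of the following cases:
\begin{itemize}
\item both parameters have trivial monodromy, for example when each $\Pi_{m,w}$ is unramified, a principal series or supercuspidal;
\item both $\Pi_{m,w}$ are discrete series, for example twists of Steinberg;
\item $\Pi_{n,w}$ has been twisted by a conjugate self-dual character outside a certain finite set.
\end{itemize}
We make two assumptions throughout the paper.
\begin{itemize}
\item[(A)] There is a finite place $v_0$, split in $E$, at which $\pi_{v_0}$ is supercuspidal.
\item[(B)] No non-split finite place is exceptional.
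\end{itemize}

Let $S\sqcup\{v_0\}$ be the set of places above a sufficiently large finite set of primes. Let $\TT$ be the complex spherical Hecke algebra at the split places outside this set, and let $\fm\subset\TT$ be the maximal ideal of $\pi$. At $v_0$ we fix a cuspidal idempotent $\epsilon$ with $J_{\pi_{v_0}}(\epsilon)\neq0$. We call $f_S=\otimes_{v\in S}f_v$ \emph{regular} if each $f_v$ is supported on elements which are regular semisimple for $H\times H$. Such an $\epsilon$ exists, and so does a regular $f_S$ with $J_{\pi_S}(f_S)\neq0$ (see \S\ref{reps}). We put $f^t(g)=f(g^{-1})$ and write $R(f)$ for the Hecke action. For $K$ small and $T,T'\in\TT$, set
\[
Z=R(f_S\otimes\epsilon\otimes T)Y,\qquad Z'=R\big((\epsilon\otimes T')^t\big)Y .
\]

\subsection{}
Our main result is the following.

\begin{Theorem}\label{main}
Assume {\rm(A)} and {\rm(B)}, and let $f_S$ be regular. There is $T_0\in\TT\smallsetminus\fm$ such that, for all $T,T'\in T_0\TT$, the cycles $Z,Z'$ are homologically trivial, their Beilinson--Bloch height is defined, and
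\[
\frac{\vol(K_H)^2}{\vol(K)}\,\langle Z,Z'\rangle
=C\,\frac{L'(1/2,\Pi)}{L(1,\pi,{\rm Ad})}\,J_\pi(f_S\otimes\epsilon\otimes TT').
\]
The constant $C\neq0$ depends only on $E/F$, on $n$ and on the Haar measures.
\end{Theorem}

This gives a case of the Beilinson--Bloch conjecture.

\begin{Corollary}\label{cor}
Assume {\rm(A)} and {\rm(B)}. If $L'(1/2,\Pi)\neq0$, then for small $K$ the Chow group ${\rm CH}^n(X)^0_\CC$ of homologically trivial cycles has non-zero localization at $\fm$. A non-zero element is given by a Hecke translate of $Y$.
\end{Corollary}

The result which takes the place of a semi-stable model is the following.

\begin{Theorem}\label{bad}
In the situation of Theorem \ref{main}, the local height of $Z$ and $Z'$ is zero at every place above $S\cup\{v_0\}$.
\end{Theorem}

The idea is this. Regularity of $f_v$ separates the images of $Z$ and $Z'$ under the Hodge--Tate period map. The local height is then controlled by one morphism of sheaves on $\Bun_H$. On the basic stratum this morphism is a period on a definite unitary group, which vanishes because $L(1/2,\Pi)=0$. On the other strata it vanishes by a weight argument and by a local--global compatibility for Igusa varieties, which we prove at all primes and in each degree (Theorem \ref{lgc}). The second ingredient is an exact archimedean arithmetic fundamental lemma (Theorem \ref{arch}), which we prove by computing the moments of its two sides.

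\subsection{}
We end with earlier work and with what remains open. The case $n=1$ is the formula of Gross--Zagier and Yuan--Zhang--Zhang \cite{GZ,YZZ}. The relative trace formula strategy is due to W.~Zhang \cite{Z1} and was developed by Rapoport--Smithling--Zhang \cite{RSZ}. The arithmetic fundamental lemma is proved in \cite{Z4,MZ}. The closest global result in the literature is the $p$-adic formula of Disegni--Zhang \cite{DZ}. They assume that $E/F$ is unramified, that the conductors at inert places are at most $1$, and that one factor is unramified at each split place; they also use a hypothesis on the tempered cohomology of $X$. At infinity, Qiu \cite{Q} gives a comparison for the two-ball, modulo orbital integrals.

Several of our ideas have predecessors. The use of Thom forms as Gaussian test functions is due to Mihatsch--Sankaran--Yang \cite{MSY}. Killing local terms by Hecke operators goes back to \cite{YZZ,LL}. Our count of fixed points follows \cite{HT,Sh}, and the use of purity to prevent cancellation comes from Taylor--Yoshida \cite{TY}. We rely on the Igusa stacks of \cite{D1,D2,Ki}. We also use the endoscopic classification for generic parameters \cite{Mo,KMSW}, whose last hypothesis is removed in \cite{HD}.

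We do not prove the whole conjecture. We do not remove (A) or (B), we do not treat non-regular $f_S$, and we do not evaluate $C$. The non-compact case $F=\QQ$, which is the setting of \cite{ZZ}, is also left open.

\section{Preliminaries}

\subsection{Representations and test functions}\label{reps}
For a non-split place $v$, let $H^{(v)}\subset G^{(v)}$ be the nearby groups over $F$, obtained by changing $\VV_n$ at $v$ only. If $v$ is archimedean, the new signature is $(n-1,1)$. We use two known facts.
\begin{itemize}
\item[(R1)] An automorphic representation of one of the unitary factors of $G^{(v)}$ with the Hecke eigenvalues $\fm$ has base change $\Pi_m$ at every finite place. This remains true if finitely many places are omitted from $\TT$ \cite{Ra,KMSW}.
\item[(R2)] Since $L(1/2,\Pi)=0$, the $H^{(v)}$-period vanishes on automorphic forms on $G^{(v)}$ with the eigenvalues $\fm$ \cite{BLZZ}.
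\end{itemize}
All our assumptions hold for $\Pi^\vee$ as well.

Let $c$ be a matrix coefficient of $\pi_v$ with $\int_Hc=1$. By multiplicity one, $\mathcal L_vJ_{\pi_v}$ is represented by the locally integrable function $\iint c(h_1gh_2)\,dh_1dh_2$. So it is non-zero on the regular set (Ichino--Zhang \cite[Appendix A]{Z2}).

By \cite{BK}, each factor of $\pi_{v_0}$ contains an irreducible representation of a maximal compact subgroup $K_{0,m}$ which has no vector fixed by $N\cap K_{0,m}$, for any unipotent radical $N\neq1$. Let $\epsilon_m$ be its idempotent and put $\epsilon=\epsilon_n\otimes\epsilon_{n+1}$. Each $\epsilon_m$ is a cusp form, so its non-elliptic regular orbital integrals vanish. Since $\pi_{v_0}$ is irreducible, we have $J_{\pi_{v_0}}(\epsilon)\neq0$ after replacing $\epsilon$ by a conjugate.

\subsection{Shimura varieties and local heights}\label{heights}
At a complex place above $v$, the variety $X$ is the Shimura variety of $G^{(v)}$. The product of $X$ with the Shimura variety of a torus is a PEL moduli space of triples $(A_0,A_n,A_{n+1})$, in which $Y$ is the locus $A_{n+1}=A_n\times A_0$ \cite{RSZ}. Taking this product amounts to a finite extension of $E$, and we do so without comment.

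Let $w$ be a finite place, let $\breve E$ be the completed maximal unramified extension of $E_w$, and fix $\ell$ prime to $w$ and an isomorphism $\Ql\cong\CC$. A cycle $Z'$ of codimension $n$ has a trace map
\[
\tr_{Z'}:H^{2n-1}(|Z'|_{\breve E},\Ql(n))\longrightarrow H^1(\breve E,\Ql(1))=\Ql .
\]
By Poincar\'e duality, the class of $Z'$ in $H^{2n}(X_{\breve E},\Ql(n))$ is zero if and only if $\tr_{Z'}$ kills $H^{2n-1}(X_{\breve E},\Ql(n))$. Suppose that $Z,Z'$ are disjoint and that both classes are zero. Choose $\xi\in H^{2n-1}((X\smallsetminus|Z|)_{\breve E},\Ql(n))$ whose boundary is the class of $Z$. Beilinson's local height is
\[
\langle Z,Z'\rangle_w=\tr_{Z'}(\xi)\log q_w .
\]
The sign is fixed so that, on a smooth proper model, $\tr_{Z'}(\xi)$ is the intersection number of extensions of the two cycles; see \cite{Be}, \cite[Appendix B]{LL}. At a complex place, $\langle Z,Z'\rangle_w=\int_Zg$, where $dd^cg+\delta_{Z'}=0$ and $dd^c\log|z|^2=\delta_0$. The height is the sum over all $w$. The values we find do not depend on $\ell$.

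\subsection{Orbital integrals}\label{orb}
We recall the Jacquet--Rallis comparison \cite{Z2}. Let $\mathbf G=\GL_n\times\GL_{n+1}\supset\mathbf H=\GL_n$. Let $\cR$ be the ring of bi-$\mathbf H$-invariant regular functions on $\mathbf G$. The quotients $H\backslash G/H$ for all hermitian spaces are one and the same $F$-form $\cA$ of ${\rm Spec}\,\cR$. For $x\in\GL_{n+1}$ put
\[
\Delta_+(x)=\det(e,xe,\dots,x^ne),\qquad\Delta_-(x)=\Delta_+({}^tx).
\]
An element $(g_1,g_2)$ is regular semisimple if $\Delta_+\Delta_-$ is non-zero at $g_1^{-1}g_2$. Its stabilizer is then trivial, and $\Orb(g,f)=\iint f(h_1gh_2)\,dh_1dh_2$.

Put $G'={\rm Res}_{E/F}\mathbf G$, $H_1={\rm Res}_{E/F}\mathbf H$ and $H_2=\mathbf G_F$. The map $g\mapsto\sigma=g\bar g^{-1}$ identifies $H_1\backslash G'/H_2$ with $\cA$. A regular point of $\cA(F_v)$ corresponds to one orbit in $G'(F_v)$, and to one orbit for exactly one hermitian space. The same holds over $F$. Fix a non-zero $\imath\in E$ of trace zero, write $y=g_1^{-1}g_2$, and put
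\[
\omega(g)=\eta_v\big(\imath^{n(n+1)/2}\Delta_+(y\bar y^{-1})\det\bar y^{\,n}\big),\qquad
\Theta(g)=|\Delta_+(\sigma_2\sigma_1^{-1})|_{E_v}.
\]
The sign $\omega$ is the transfer factor; it transforms under $H_2$ by $\eta^{n+1}\boxtimes\eta^n$. The function $\Theta$ transforms under $H_1$ by $|\det|_{E_v}$. Both satisfy a product formula. For $g$ above a regular point $a$, set
\[
O_s(a,f')=\iint(\omega\,\Theta^sf')(h_1gh_2)\,dh_1dh_2,\qquad\partial O=\tfrac{d}{ds}O_s\big|_{s=0}.
\]
We say that $f'$ \emph{matches} $f$ if $O_0(\cdot,f')$ equals $\Orb(\cdot,f)$ on the orbits of $G(F_v)$ and vanishes on all other regular orbits.

At an inert place $v\notin S$ the unit functions match \cite{Yu}. For $\gamma\in G^{(v)}(F_v)$ above $a$, the arithmetic fundamental lemma \cite{Z4,MZ} reads
\begin{equation}\label{afl}
\partial O(a,\mathbf 1)=\Int_v(\gamma)\log q_w ,
\end{equation}
where $\Int_v$ is the intersection number on the Rapoport--Zink space. (Our $s$ is the negative of the one in \cite{RSZ}.)

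\section{The cohomology of Igusa varieties}\label{igusa}

In this section we fix $v\in S$, of residue characteristic $p$, a place $w\mid v$, and $m\in\{n,n+1\}$. We put $U=U(\VV_m)$ and write $\TT,\fm,\epsilon$ for the factors belonging to $U$. Let $\cS$ be the Shimura variety of $U$ over $\breve E$, with infinite level at $v$ and a fixed level away from $v$.

\subsection{The Igusa sheaf}\label{sheaf}
We have the period map $\HT:\cS\to\PP=\PP^{m-1}$ and the map $\beta:[\PP/U(F_v)]\to\Bun_U$. The map $\beta$ is cohomologically smooth \cite{FS} and its non-empty geometric fibers are connected \cite{GL}. We replace $\Bun_U$ by the image of $\beta$. Its strata are totally ordered, and they are as follows.
\begin{itemize}
\item If $v$ is not split, there is the open basic stratum, and there is a stratum with group $J_h=D_h^\times\times U_{m-2h}$ for each $h\geq1$ up to the Witt index.
\item If $v$ is split, there is a stratum with group $J_h=D_h^\times\times\GL_{m-h}$ for $1\leq h\leq m$.
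\end{itemize}
Here $D_h$ is a division algebra of degree $h$ over $E_w$, and $J_h$ is an inner form of a Levi subgroup $M_h$ of $U(F_v)$. Let $i_h$ be the inclusion of the stratum and put $d_h=m-h$. Let $\Lambda$ be the ring of integers of a large finite extension of $\QQ_\ell$. Sheaves of $\Lambda$-modules are compatible systems modulo powers of $\ell$. We use the following results.

\smallskip\noindent(I1) There is an Igusa stack $\bar\pi:\cI\to\Bun_U$ with
\[
[\cS/U(F_v)]=\cI\times_{\Bun_U}[\PP/U(F_v)].
\]
It is equivariant for Hecke operators away from $v$ and functorial in the Shimura datum \cite[Theorem I]{D2}, \cite{Ki}.

\smallskip\noindent(I2) The complex $\cF=R\bar\pi_*\Lambda$ commutes with base change and is Verdier self-dual. We have $i_h^*\cF=R\Gamma(\Ig^h)$ and $i_h^!\cF=R\Gamma_c(\Ig^h)$. The Igusa variety $\Ig^h$ is a pro-\'etale tower of perfections of smooth affine varieties of dimension $d_h$ over $\overline{\mathbb F}_p$. Over a point of the stratum with values in $\CC_p$, the fiber of $\HT$ has the points $\Ig^h(\mathcal O_{\CC_p^\flat})$. A central element $z\in D_h^\times$, a value of the Newton cocharacter, acts as a $q$-Frobenius up to finite order.

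These statements are in \cite{CS,D1} for Hodge type. They apply here because the Igusa stack of the PEL variety of \S\ref{heights} is the product of $\cI$ with that of a torus. At a basic point over a non-split $v$, the variety $A_m$ is isogenous to $A_0^m$ and $\Hom(A_0,A_m)_\QQ$ is the nearby hermitian space. So the basic stalk of $\cF$ is the space of automorphic forms on the definite nearby group.

\smallskip
An irreducible representation of $J_h$ has \emph{weight} $i$ if $z$ acts by a scalar of absolute value $q^{i/2}$. By Deligne, $H^i(\Ig^h)$ has weights $\geq i$ and $H^i_c(\Ig^h)$ has weights $\leq i$.

\smallskip\noindent(I3) We have $i_h^!\Lambda=\delta_h[-2d_h]$, where $\delta_h$ is the modulus character of weight $2d_h$ \cite{HI}. For non-split $v$ it is $|{\rm Nrd}|^{\pm(m-h)}$, with a sign independent of $m$.

\smallskip\noindent(I4) The excursion algebra acts on all sheaves on $\Bun_U$. On an irreducible representation $\sigma\otimes\delta_h^{1/2}$ of $J_h$ it acts through the Fargues--Scholze parameter of $\sigma$, composed with the Levi embedding \cite[Theorem IX.7.2]{FS}. For unitary groups and inner forms of general linear groups over any $p$-adic field, this parameter is the semisimplified classical one \cite[Theorem II]{D2}, \cite{HKW}.

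\smallskip
Modulo each power of $\ell$, the sheaf $\cF$ is the direct sum of its parts $\cF_c$, where $c$ runs over the connected components of the space of parameters. By (I4), each $c$ involves only finitely many Bernstein components on each stratum. So each stalk of $\cF_c$ is generated by its invariants under one pro-$p$ subgroup, and these form a perfect complex of $\Lambda$-modules.

We now invert $\ell$ in all groups of morphisms and adjoin images of idempotents. Then the stalks of $\cF_c$ have finite length, and an endomorphism which kills their cohomology is nilpotent. Hence $\epsilon\cF_c$ is a finite direct sum of simultaneous generalized eigenspaces for $\TT$ and the excursion algebra. We call those with eigenvalues $\fm$ the \emph{$\fm$-blocks}. Each has a parameter.

\begin{Theorem}\label{lgc}
\begin{itemize}
\item[a)] If $v$ is not split, the parameter of every $\fm$-block has base change $\phi_m$.
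\item[b)] If $v$ is split, then $\epsilon H^*(\Ig^h)_\fm$ has weights $\geq d_h$.
\end{itemize}
\end{Theorem}

Assumption (B) is not used here. Both statements pass to direct summands. So for the proof we may choose a further split place $v_1$, take Iwahori level $I$ there, and omit $v_1$ from $\TT$.

\subsection{Counting fixed points}
Let ${\rm LJ}$ be the Jacquet--Langlands map from virtual representations of $M_h$ to those of $J_h$.

\begin{Proposition}\label{trace}
Let $r$ be the normalized Jacquet functor to $M_h$ which governs matrix coefficients along the positive powers of $z$. As virtual representations of $J_h$,
\[
[\epsilon H^*_c(\Ig^h)_\fm]=\pm\tfrac1m\,\delta_h^{1/2}\otimes{\rm LJ}\,r\,[\epsilon H^*(\cS_{\CC_p})_\fm].
\]
In particular, all terms on the left have the parameter of $\Pi_m$ at $v$, and weight $\leq d_h$.
\end{Proposition}

\begin{proof}
Let $t$ be the characteristic function of $I\lambda(\varpi)I$ for a regular dominant cocharacter $\lambda$. It is invertible in the Iwahori--Hecke algebra. Its powers $t^j$, $j\geq1$, are supported on elements with distinct eigenvalues. Let $f^v$ be the function with components $\epsilon$, $t^j$ and $T\in\TT$, and with units elsewhere. For $\varphi\in C_c^\infty(J_h)$ let $\varphi_k$ be its translate by $z^k$.

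For large $k$ there is $f_k\in C_c^\infty(U(F_v))$ with the following properties \cite[Lemma 3.9]{Sh}. Its regular orbital integrals agree with those of $\varphi_k$ on the classes coming from the support of $\varphi_k$, and vanish on all other classes. Moreover,
\[
\tr(f_k\mid\pi')=\pm\tr(\varphi_k\mid\delta_h^{1/2}\otimes{\rm LJ}\,r\,\pi')
\]
for all $\pi'$. For large $k$, distinct classes in the support of $\varphi_k$ remain distinct in $U(F_v)$.

For the rest of the count, we pass to infinite level at all places. For large $k$, Fujiwara's theorem \cite{Fu} computes traces by counting fixed points, which are isolated at finite level. So
\begin{equation}\label{lef}
\tr(\varphi_kf^v\mid H_c^*(\Ig^h))=\sum_\gamma\vol\big(\Ig^h(\overline{\mathbb F}_p)^\gamma\big)\,O_\gamma(\varphi_kf^v).
\end{equation}
Here $\gamma$ runs over the conjugacy classes of $J_h\times U(\bA_f^v)$, and $O_\gamma$ is the ordinary orbital integral. The volume is taken with the Haar measure of the centralizer. Fix $\CC_p\cong\CC$. The topological Lefschetz formula gives the same expression for $\tr(f_kf^v\mid H^*(\cS_{\CC_p}))$, with $\cS(\CC)^\gamma$ in place of $\Ig^h(\overline{\mathbb F}_p)^\gamma$. Indeed, the fixed points are holomorphic and non-degenerate, so each counts once.

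A class $\gamma$ which contributes to either sum is induced by a quasi-isogeny. So all its components have the same characteristic polynomial $\chi\in E[X]$. This polynomial is separable because of $t^j$, and irreducible because of $\epsilon$. Put $L=E[X]/\chi$.

Transfer $\gamma_v$ and its centralizer torus from $J_h$ to $M_h$. Let $y\in\PP(\CC_p)$ be an eigenline in the block $\GL_h$. It lies in the stratum $h$, and its bundle is induced from this torus. So (I2) identifies $\HT^{-1}(y)$ with $\Ig^h(\mathcal O_{\CC_p^\flat})$, equivariantly for the centralizer of $\gamma$. A point of the latter set fixed by $\gamma$ is defined over $\overline{\mathbb F}_p$, because the fixed points are isolated at finite level. Hence
\[
\Ig^h(\overline{\mathbb F}_p)^\gamma=\cS(\CC)^\gamma\cap\HT^{-1}(y).
\]

The set $\cS(\CC)^\gamma$ is empty unless $L$ is a CM field with $\bar X=X^{-1}$. In that case a fixed point is a hermitian $L$-line, with an identification of its finite part with $(\VV_{m,f},\gamma)$. The line must be negative at exactly one archimedean place, which is one of the $m$ places above the given complex place of $E$. Each of these $m$ choices gives exactly one line. Indeed, $L$ is a field, so there is a single reciprocity condition, and it says that the underlying hermitian $E$-space is coherent.

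Thus $\cS(\CC)^\gamma$ consists of $m$ orbits of equal volume. By functoriality of $\HT$ for special points, their periods are the $m$ eigenlines of $\gamma_v$. So \eqref{lef} equals $\frac1m\tr(f_kf^v\mid H^*(\cS_{\CC_p}))$.

For fixed $\varphi$ and $T$, both traces are finite linear combinations of functions $a^kb^j$ with $ab\neq0$. So the identity also holds for $k=j=0$. Varying $\varphi$ and $T$ gives the formula. The last assertion follows from (R1), (I4) and Casselman's criterion for temperedness.
\end{proof}

\subsection{Proof of Theorem \ref{lgc}}
a) Let $\cG\neq0$ be an $\fm$-block, and consider the stratum which is open in its support. If it is the basic stratum, the claim follows from (R1) and (I4). Otherwise it is a stratum $h$, and $i_h^!\cG=i_h^*\cG$. By (I2), the group $H^i(i_h^!\cG)$ has weights both $\leq i$ and $\geq i$. So there is no cancellation between different degrees, and the virtual representation $[i_h^!\cG]$ is not zero. It is the part of $[\epsilon H_c^*(\Ig^h)_\fm]$ which has the parameter of $\cG$. Now apply Proposition \ref{trace}.

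b) By Poincar\'e duality, and since we may replace $\Pi$ by $\Pi^\vee$, it suffices to show that $\epsilon H^*_c(\Ig^h)_\fm$ has weights $\leq d_h$. We use descending induction on $h$; the case $h=m$ is clear.

At maximal level at $v$, the Shimura variety has a smooth proper model carrying a versal one-dimensional divisible $\mathcal O_{F_v}$-module of height $m$ \cite{HT,RSZ}. Its special fiber is stratified by the loci $C_h$ where the connected part has height $h$. Up to perfection, $\Ig^h\to C_h$ is a torsor under a maximal compact subgroup of $J_h$. Let $\mathcal L$ be the local system on $C_h$ given by a smooth irreducible representation of this subgroup. Let ${\rm IC}$ be its intermediate extension, placed so that $\mathcal L$ is in degree $0$.

For $h'>h$, the sheaf $\mathcal H^j{\rm IC}|_{C_{h'}}$ has weights $\leq j$, and it vanishes unless $j<d_h-d_{h'}$. By versality, ${\rm IC}$ is a smooth pullback from a stack of truncated divisible modules. So this sheaf becomes constant on $\Ig^{h'}$, compatibly with Hecke operators. By induction, the $(\epsilon,\fm)$-part of its compactly supported cohomology has weights $\leq j+d_{h'}<d_h$.

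Therefore, in weights $>d_h$, the group $\epsilon H_c^i(C_h,\mathcal L)_\fm$ agrees with $\epsilon H^i(\overline C_h,{\rm IC})_\fm$, which is pure of weight $i$. A weight $>d_h$ can thus occur in only one degree, and Proposition \ref{trace} excludes it. \qed

\section{Vanishing of the local heights at the bad places}

\subsection{Tubes around the diagonal}
Let $v\in S$. The flag variety of $G$ is $\PP_G=\PP^{n-1}\times\PP^n$, and that of $H$ is the diagonal $\PP_H=\PP^{n-1}$. Let $\cU\subset\PP_G$ be a quasi-compact $K_v$-stable open subset containing $\PP_H$, and put
\[
\cW=\HT^{-1}(\cU)/K_v\subset X_{\breve E}^{\rm an}.
\]
This is a quasi-compact neighborhood of $Y$. Its cohomology is finite-dimensional, and the Hecke operators away from $v$ act on it.

\begin{Proposition}\label{tube}
The map $\tr_Y$ vanishes on $\epsilon H^{2n-1}(\cW,\Ql(n))_\fm$.
\end{Proposition}

\begin{proof}
Let $\cF_H$ and $\cF_G=\cF_n\boxtimes\cF_{n+1}$ be the Igusa sheaves, and let $j:\Bun_H\to\Bun_G$ be the natural map. It sends the basic stratum to the basic stratum, and the stratum $h$ to the stratum $(h,h)$.

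\emph{Step 1: the trace comes from $\Bun_H$.} The source and target of $\HT:Y\to[\PP_H/K_{H,v}]$ are cohomologically smooth of the same dimension. So Poincar\'e duality and a Haar measure on $H(F_v)$ trivialize $\HT^!\Lambda$, compatibly with all changes of level and all Hecke translations. By (I1), this sheaf is the pullback of $\bar\pi^!\Lambda$. Since $\beta$ has connected fibers, the trivialization descends to $\cI_H$.

By adjunction we obtain a Hecke invariant map $\cF_H\to\Lambda$. Composing with restriction from $\cI_G$ to $\cI_H$ gives
\[
{\rm per}:j^*\cF_G\longrightarrow\cF_H\longrightarrow\Lambda .
\]
By construction, $\tr_Y$ factors, up to a volume, through the composite
\[
H^*(\cW)=H^*([\cU/K_v],\beta^*\cF_G)\to H^*([\PP_H/K_{H,v}],\beta^*j^*\cF_G)
\xrightarrow{\rm per}H^*([\PP_H/K_{H,v}],\Lambda).
\]
Only finitely many components $c$ contribute to $H^*(\cW)$. So it is enough to show that ${\rm per}$ vanishes on $j^*\cG$, where $\cG=\cG_n\boxtimes\cG_{n+1}$ is a product of $\fm$-blocks.

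\emph{Step 2: the basic stratum.} Suppose that $v$ is not split. The basic stalk of $\cG$ is a space of automorphic forms on $G^{(v)}$, placed in degree $0$. On the basic stalk, $\cF_H\to\Lambda$ is an $H^{(v)}(\bA_f)$-invariant functional, hence a multiple of the integral. So ${\rm per}$ is a multiple of the $H^{(v)}$-period, which vanishes by (R2).

\emph{Step 3: the other strata.} By excision, it remains to show that
\[
\Hom(i_h^*j^*\cG,\,i_h^!\Lambda)=0
\]
for each stratum $h$ of $\Bun_H$. Put $d=n-h$, so that the two Igusa varieties have dimensions $d$ and $d+1$. Write $\delta,\delta'$ for the characters $\delta_h$ of the two factors. By (I3), our group is built from subquotients of the groups
\[
{\rm Ext}^{i+i'-2d}\big(\sigma\delta^{1/2}\otimes\sigma'\delta'^{1/2},\,\delta\big),
\]
taken for the group $J_h$ of $H$. Here $\sigma\delta^{1/2}$ is an irreducible constituent of $H^i(i_h^*\cG_n)$, and $\sigma'\delta'^{1/2}$ is one of $H^{i'}(i_h^*\cG_{n+1})$.

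Suppose that such a group is not zero. Then $i+i'\geq2d$. Since $z$ is central, the weights of the two constituents add up to $2d$. If $v$ is split, this contradicts Theorem \ref{lgc}(b).

Let $v$ be non-split. The two weights are at least $i$ and $i'$. So they equal $i$ and $i'$, we have $i+i'=2d$, and the Ext group is a Hom group. As Igusa varieties are affine, $i\leq d$ and $i'\leq d+1$. Hence the weights of $\sigma,\sigma'$ are $0$ and $-1$, in some order.

Let $\rho,\rho'$ be the $D_h^\times$-components of $\sigma,\sigma'$. The one of weight $0$ is unitary. Restricting the non-zero homomorphism to $D_h^\times$ gives
\[
\rho'\cong\rho^\vee\otimes|{\rm Nrd}|^{\pm1/2}.
\]
By (I4) and Theorem \ref{lgc}(a), $\phi_n$ contains $[\phi_\rho]$ and $\phi_{n+1}$ contains $[\phi_{\rho'}]$. Replacing $\psi$ by $\psi^{c\vee}$ in Definition \ref{exc} changes the sign of the exponent. So $v$ is exceptional, contrary to (B).
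\end{proof}

\subsection{Proof of Theorem \ref{bad} at $S$}
Let $v\in S$. If $g\PP_H$ meets $\PP_H$, then $g_1^{-1}g_2$ has an eigenline orthogonal to $e$, so $g$ is not regular. Hence the Hodge--Tate periods of $Z$ lie in a compact $K_v$-stable subset of the Berkovich space $\PP_G$ which is disjoint from $K_v\PP_H$. This subset does not depend on $T$. Choose $\cU$ disjoint from it. Then $\cW$ contains $|Z'|$ and does not meet $|Z|$.

Choose $T_0\notin\fm$ which kills all generalized eigenspaces except that of $\fm$ in $H^{2n-1}(\cW)$ and in $H^*(X_{\breve E})$. For $\xi\in H^{2n-1}(\cW,\Ql(n))$, Proposition \ref{tube} gives
\[
\tr_{Z'}(\xi)=\tr_Y(\epsilon T'\xi)=0 .
\]
In particular the class of $Z'$ on $X_{\breve E}$ is zero. The same argument for $\Pi^\vee$, with $\cU=\PP_G$, shows that the class of $R(\epsilon\otimes T)Y$ is zero, and hence so is that of $Z$. So both cycles are homologically trivial and the local height is defined. It vanishes because the class $\xi$ of \S\ref{heights} can be restricted to $\cW$. \qed

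\subsection{The remaining split places}
\begin{Lemma}\label{split}
Let $v$ be any split place. On the smooth model with maximal level at $v$, the reductions of $|Z|$ and $|Z'|$ are disjoint.
\end{Lemma}
\begin{proof}
We recall the argument of \cite[\S8]{RSZ}. A common point gives a self-quasi-isogeny $x$ of some $A_n\times A_0$. It is regular semisimple, because $S$ contains a place of another residue characteristic. Let $e:A_0\to A_n\times A_0$ be the inclusion. Then $e,xe,\dots,x^ne$ form a quasi-isogeny $A_0^{n+1}\to A_n\times A_0$. But the divisible $\mathcal O_{F_v}$-module of the source is \'etale, while that of the target has dimension one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bad} at $v_0$]
Let $q$ be the map from $X_{\breve E}$ to the smooth model of level $K_{0,n}\times K_{0,n+1}$ at $v_0$. Let $B$ be the reduction of $R(T'^t)Y$. Lemma \ref{split} applies to this cycle too, so $B$ is disjoint from the reduction of $|Z|$.

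Along $B$, the divisible module of height $n+1$ has a non-zero \'etale part. So the stalks of $Rq_*\Ql$ along $B$ are induced from a proper parabolic subgroup of $K_{0,n+1}$, with trivial action of its unipotent radical \cite[\S IV.2]{HT}. Thus $\epsilon$ kills $H^*(B,Rq_*\Ql)$.

By proper base change, $\tr_{Z'}$ factors through $\epsilon H^{2n-1}(B,Rq_*\Ql(n))=0$. This applies to classes on $X_{\breve E}$, and also to the class $\xi$, which can be restricted to $B$. The class of $Z$ vanishes by the same argument with $\epsilon^t$.
\end{proof}

\section{The archimedean places}

In this section $E_v/F_v=\CC/\RR$. Let $G'=\mathbf G(\CC)$, with maximal compact subgroup $K'$, and let
\[
G^c=U(n)\times U(n+1),\qquad G^*=U(n-1,1)\times U(n,1).
\]
The symmetric space $D$ of $G^*$ is a product of two balls, with diagonal $D_H$. Its compact dual is $\check D=\PP^{n-1}\times\PP^n$, with diagonal $\check D_H$. The base points of $D$ and $\check D$ have the same stabilizer $K_\infty$.

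We take Haar measures on the real forms from fixed complex volume forms. Then each group has the integration formula $dg=dh_1\,dh_2\,da$, with one measure $da$ on $\cA(\RR)$. We scale so that $G^c$ and $U(n)$ have volume one.

Let $\Omega$ be the Casimir operator of $\mathbf G$ for the trace form. It is the Laplacian $\Box$ on forms on $\check D$, and it is $-\Box$ on forms on $D$. On $G'$ let $\Omega$ denote the mean of the holomorphic and antiholomorphic Casimir operators. On holomorphic functions of $\sigma=g\bar g^{-1}$ it acts as the Casimir operator of $\mathbf G$.

Let $\mu$ be an entire function with $\mu(0)=1$ such that $r\mapsto\mu(-r^2)$ is the Fourier transform of a function in $C_c^\infty(\RR)$. Put $\mu_1(x)=(\mu(x)-1)/x$. The operator $\mu(\Omega)$ is an average of the wave operators $\cos(r\sqrt{-\Omega})$. By finite propagation speed, it sends compactly supported distributions which are finite under the maximal compact subgroup to compactly supported smooth functions.

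\subsection{The statement}
Let $\fp',\fp_1,\fp_2$ be the tangent spaces of the symmetric spaces of $G',H_1,H_2$. Then $\dim\fp'=\dim\fp_1+\dim\fp_2$. For $k\in K'$ let ${\rm jac}(k)$ be the determinant of $\fp_1\oplus{\rm Ad}(k)\fp_2\to\fp'$. It is a matrix coefficient of $\wedge^*\fp'$. Consider the regular function
\[
\theta(\sigma)=\Delta_+(\sigma_2\sigma_1^{-1})\,\Delta_+(\sigma_2^{-1}\sigma_1)
\]
on $\mathbf G$. We have $\Theta(g)=\theta(g\bar g^{-1})$.

\begin{Lemma}\label{thom}
There is a multiple $\tau$ of the measure ${\rm jac}(k)\,dk$ such that, for $Q\in\cR$ and ${\rm Re}\,s\geq0$,
\[
\langle\tau,\omega\Theta^sQ\rangle=M(s,Q):=\int_{G^c}|\theta|^sQ\,dg .
\]
\end{Lemma}
\begin{proof}
A regular orbit in $G'$ meets $K'$ if and only if it corresponds to an orbit of $G^c$. Indeed, every element of $U(n+1)$ is $U(n)$-conjugate to a symmetric one.

At a regular $k$ we have ${\rm jac}(k)\neq0$, because the stabilizer is trivial. So the totally geodesic subspaces $H_1K'/K'$ and $kH_2K'/K'$ meet transversally, hence in one point. By the coarea formula, $|{\rm jac}|\,dk$ pushes forward to a constant multiple of $da$ on the image of $G^c$.

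The function ${\rm jac}$ transforms under $O(n)\times O(n+1)$ by $\det^{n+1}\boxtimes\det^n$, as $\omega$ does. So the sign of $\omega\cdot{\rm jac}$ is a locally constant function on the regular orbits of $G^c$. These form a connected set, because the non-regular elements of $G^c$ have real codimension $2$. So the sign is constant. Finally, $\Theta=|\theta|$ on $K'$.
\end{proof}

Let $\mathsf C$ be contraction with the K\"ahler form, scaled so that $dd^c\mathsf C\alpha=\Box\alpha$ for closed $\alpha$ of pure type. The scaling is the same on $D$ and $\check D$. The current
\[
g_\mu=-\mathsf C\,\mu_1(\Omega)\,\delta_{D_H}
\]
satisfies $dd^cg_\mu+\delta_{D_H}=\mu(\Omega)\delta_{D_H}$. So it is a Green current for $D_H$, supported within bounded distance of $D_H$. For regular $\gamma\in G^*$ put $\Int_\mu(\gamma)=\int_{\gamma D_H}g_\mu$.

\begin{Theorem}\label{arch}
Put $\tau_\mu=\mu(\Omega)\tau\in C_c^\infty(G')$.
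\begin{itemize}
\item[a)] The function $\tau_\mu$ matches the constant function $1$ on $G^c$.
\item[b)] We have $\partial O(a,\tau_\mu)=\Int_\mu(\gamma)$ if $a$ comes from $\gamma\in G^*$, and $\partial O(a,\tau_\mu)=0$ if $a$ comes from neither $G^*$ nor $G^c$.
\end{itemize}
\end{Theorem}

\subsection{Proof of Theorem \ref{arch}}
All the functions of $a$ in question are integrable, compactly supported, and continuous on the regular set. So they are determined by their integrals against the polynomials $Q\in\cR$.

\emph{Step 1: the radial part of $\Omega$.} The open set $\Delta_+\neq0$ of $\GL_{n+1}$ is an $\mathbf H$-torsor over ${\rm Spec}\,\cR$. So, for an integer $k\geq0$, the space $\theta^k\cR$ consists of all semi-invariant functions with the character of $\theta^k$. It is therefore stable under $\Omega$. The operator $\Omega_s=\theta^{-s}\circ\Omega\circ\theta^s$ is a polynomial in $s$, so it preserves $\cR$ for all $s\in\CC$.

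The operator $\Omega$ preserves the degrees of homogeneity in $\sigma_1$ and $\sigma_2$. It does not increase the orders of the poles along $\det\sigma_1=0$ and $\det\sigma_2=0$. These four numbers are additive in products, so the same holds for $\Omega_s$. Hence $\cR$ is a union of finite-dimensional subspaces stable under all $\Omega_s$, and $\Omega_s1$ is a constant. This constant is real for real $s$, since for $s=k$ it is an eigenvalue of $\Omega$.

\emph{Step 2: moments on $G'$.} For ${\rm Re}\,s$ large, $\omega\Theta^sQ$ is differentiable to high order and $\Omega(\omega\Theta^sQ)=\omega\Theta^s\,\Omega_sQ$. Paired with these functions, the wave equation becomes a finite system of ordinary differential equations. With Lemma \ref{thom} we obtain
\begin{equation}\label{mom}
\int O_s(a,\tau_\mu)\,Q(a)\,da=\int_{G'}\tau_\mu\,\omega\Theta^sQ\,dg=M\big(s,\mu(\Omega_s)Q\big).
\end{equation}
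All terms are holomorphic on a half-plane containing $s=0$, so the identity holds there.

On $G^c$ we have $\Omega=-\nabla^2$. Write $\log\theta=u+iu'$ away from the zeros of $\theta$. Since $\Omega_s1$ is a real constant for real $s$, we get $\nabla^2u'=0$ and $\nabla u\cdot\nabla u'=0$, and $\Omega u$ is a constant $c_0$ there. Now
\[
\Omega_sQ=\Omega Q-2s\,\nabla(u+iu')\cdot\nabla Q+(\Omega_s1)Q .
\]
Multiply by $e^{su}$ and integrate by parts, with ${\rm Re}\,s$ large. The term with $u'$ drops out, and
\[
M(s,\Omega_sQ)=-M(s,\Omega Q)+(\Omega_s1)\,M(s,Q).
\]
This vanishes at $s=0$. Its derivative at $s=0$ is $\cN(Q)$, where $\cN$ is the distribution $c_0-\Omega u$ on $G^c$. Note that $\cN$ is supported on the non-regular set. Substituting $\mu(x)=1+x\mu_1(x)$ in \eqref{mom} gives (a), and also
\begin{equation}\label{der}
\int\partial O(a,\tau_\mu)\,Q(a)\,da=\int_{G^c}uQ\,dg+\cN\big(\mu_1(\Omega)Q\big).
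\end{equation}

\emph{Step 3: moments on $G^*$.} The currents $\delta_{D_H}$ and $-\mathsf C\delta_{D_H}$ are averages over $U(n-1,1)$ of Dirac currents at the base point. Pairing the two Dirac currents gives a matrix coefficient of $K_\infty$. It defines a distribution $\nu$ on $G^*$, supported on $K_\infty$, and unfolding gives $\Int_\mu=\Orb(\cdot,\mu_1(\Omega)\nu)$. Hence
\begin{equation}\label{momu}
\int\Int_\mu\,Q\,da=\langle\nu,\mu_1(\Omega)Q\rangle .
\end{equation}
The pairs $(D,D_H)$ and $(\check D,\check D_H)$ have the same hermitian tangent spaces at the base point, and our measures are compatible. So the same construction on $\check D$ gives the same measure $\nu$ on $K_\infty$, now regarded on $G^c$.

\emph{Step 4: the compact dual.} Let $\check g=-\mathsf C\,\Box^{-1}\delta_{\check D_H}$, where $\Box^{-1}$ is zero on harmonic forms. This is an integrable Green form for $\check D_H$, smooth away from $\check D_H$. Put $\check I(g)=\int_{g\check D_H}\check g$ for $g\in\mathbf G(\CC)$.

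This function is obtained by pulling back $\check g$ along the submersion $\mathbf G(\CC)\times\check D_H\to\check D$ and pushing forward to $\mathbf G(\CC)$. So it is a Green function for the incidence divisor, where $g_1^{-1}g_2$ has an eigenline in $e^\perp$. Generically there is only one such line, and the divisor is the reduced divisor $\Delta_-=0$. Therefore $\check I+\log|\Delta_-|^2$ is smooth. On $G^c$ we have $|\Delta_-|^2=|\theta|$, so $\check I+u$ is smooth on $G^c$.

On the other hand, $\Omega=\Box$ on $\check D$. So, up to a constant function, $\Omega\check I$ is the average $\bar\nu$ of $\nu$ over $U(n)\times U(n)$. Thus $\bar\nu-\cN$ is smooth. It is also supported on the non-regular set, so it is zero. Hence $\langle\nu,Q\rangle=\cN(Q)$ for $Q\in\cR$. Comparing \eqref{der} with \eqref{momu} proves (b). \qed

\section{Application to the height of the diagonal cycle}

\begin{proof}[Proof of Theorem \ref{main}]
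Choose $T_0$ as in the proof of Theorem \ref{bad}, for all places above $S$ at once. Put $f=f_S\otimes\epsilon\otimes TT'$ and $c_K=\vol(K_H)^2/\vol(K)$. For $R\geq1$ put $\mu^R(x)=\mu(R^2x)$. We define $f'_R=\otimes f'_v\in C_c^\infty(G'(\bA))$, matching $f$ at the finite places, as follows.
\begin{itemize}
\item At archimedean places, $f'_v=\tau_{\mu^R}$.
\item At $v\in S$, the function $f'_v$ is supported on regular orbits which come from $G(F_v)$. This is possible because the quotient map is a submersion on the regular set.
\item At $v_0$, we take $f'_{v_0}=\epsilon\otimes\epsilon^t$, which is a cusp form.
\item At the other split places $f'_v=f_v\otimes\mathbf 1$, and at the other inert places $f'_v=\mathbf 1$.
\end{itemize}
Let $K_{f'_R}$ be the automorphic kernel, and consider
\[
I(f_R',s)=\int_{[H_1]}\int_{[H_2]}K_{f'_R}(h_1,h_2)\,|\det h_1|^{-s}\,(\eta^{n+1}\boxtimes\eta^n)(h_2)\,dh_2\,dh_1 .
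\]

\emph{The geometric side.} By regularity and the product formula, $I(f_R',s)$ is the finite sum of $\prod_vO_s(a,f'_v)$ over the regular points $a\in\cA(F)$. The hermitian space of $a$ is coherent, so it differs from $\VV_n$ at some place $v$, and there $O_0(a,f_v')=0$. So $a$ contributes to the derivative only if there is exactly one such place. If $v\in S$, then $O_s(a,f'_v)$ vanishes identically. By \eqref{afl} and Theorem \ref{arch},
\begin{equation}\label{geo}
\begin{split}
I'(f_R',0)={}&\sum_{v\notin S\ {\rm inert}}\ \sum_\gamma\Int_v(\gamma)\Orb(\gamma,f^v)\log q_w\\
&+\sum_{v\mid\infty}\sum_\gamma\Int_{\mu^R}(\gamma)\Orb(\gamma,f),
\end{split}
\end{equation}
where $\gamma$ runs over the regular $H^{(v)}(F)$-double cosets of $G^{(v)}(F)$.

By basic uniformization of the smooth model, the term of an inert place is $c_K\langle Z,Z'\rangle_w$ \cite[\S8]{RSZ}, \cite[\S10]{MZ}. By complex uniformization, the term of an archimedean place is
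\[
c_K\int_{R(f)Y}-\mathsf C\,\mu^R_1(-\Box)\,\delta_Y .
\]
The harmonic part of $\delta_Y$ contributes nothing, because $R(f)Y$ is homologically trivial. On the orthogonal complement of the harmonic forms, $\mu^R_1(-\Box)-\Box^{-1}=-\Box^{-1}\mu(-R^2\Box)$ tends to zero as a smoothing operator when $R\to\infty$. So the term tends to $c_K\langle Z,Z'\rangle_w$, by the projection formula. The local heights at all other places vanish, by Theorem \ref{bad} and Lemma \ref{split}. Hence
\[
\lim_{R\to\infty}I'(f'_R,0)=c_K\langle Z,Z'\rangle .
\]

\emph{The spectral side.} Since $f'_{v_0}$ is a cusp form, $I(f'_R,s)=\sum_{\Pi'}I_{\Pi'}(f'_R,s)$, where $\Pi'$ runs over conjugate self-dual cuspidal representations \cite{Z2}. If $\Pi'_v(\tau)\neq0$, then $\Pi'_v$ has a $K'$-type in $\wedge^*\fp'$. By Kuga's lemma, its Casimir eigenvalue is then some $-\lambda_v\leq0$, and $\lambda_v=0$ only if $\Pi'_v$ is cohomological.

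The term $I_{\Pi'}(f'_R,s)$ depends on $R$ only through the factor $\prod_v\mu(-R^2\lambda_v)$. The remaining factors are summable against a large negative power of $\prod_v(1+\lambda_v)$, locally uniformly in $s$, by the rapid decay of cuspidal kernels. By dominated convergence, only the cohomological $\Pi'$ survive as $R\to\infty$. There are finitely many of these at the given level. By \cite{Ra}, we may multiply $T_0$ by an element outside $\fm$ which kills all of them except $\Pi$. We obtain the exact identity
\begin{equation}\label{exact}
c_K\langle Z,Z'\rangle=I'_\Pi(f'_1,0).
\end{equation}

By the theory of Rankin--Selberg and Flicker--Rallis periods \cite[\S3]{Z3}, $I_\Pi(f_1',s)$ is a non-zero constant times
\[
\frac{L(1/2-s,\Pi)}{L(1,\pi,{\rm Ad})}\prod_vI^\natural_{\Pi_v}(f'_v,s),
\]
where the normalized local factors are holomorphic. For matching functions, \cite[Theorem 4]{BP2} gives $I^\natural_{\Pi_v}(f'_v,0)=\kappa_vJ_{\pi_v}(f_v)$, with explicit non-zero constants $\kappa_v$ independent of $\pi_v$. Their product is the same for all incoherent $\VV_n$. At infinity we apply this, by Theorem \ref{arch}(a), to the trivial representation of $G^c$ and the function $1$. Since $L(1/2,\Pi)=0$, the theorem follows from \eqref{exact}.
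\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Choose a regular $f_S$ with $J_{\pi_S}(f_S)\neq0$, and take $T=T'=T_0$. For $T_1\in\TT\smallsetminus\fm$, Theorem \ref{main} gives $\langle T_1Z,Z'\rangle\neq0$. So $T_1Z$ is not rationally equivalent to zero. Hence the annihilator of $Z$ in $\TT$ is contained in $\fm$.
\end{proof}

\begin{thebibliography}{KMSW}
\bibitem[Be]{Be} A. Beilinson, \emph{Height pairing between algebraic cycles}, Lecture Notes in Math. 1289 (1987).
\bibitem[BP1]{BP1} R. Beuzart-Plessis, \emph{La conjecture locale de Gross--Prasad pour les repr\'esentations temp\'er\'ees des groupes unitaires}, M\'em. Soc. Math. Fr. 149 (2016); archimedean case in Ast\'erisque 418 (2020).
\bibitem[BP2]{BP2} R. Beuzart-Plessis, \emph{Plancherel formula for $\GL_n(F)\backslash\GL_n(E)$ and applications to the Ichino--Ikeda and formal degree conjectures for unitary groups}, arXiv:1812.00047.
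\bibitem[BLZZ]{BLZZ} R. Beuzart-Plessis, Y. Liu, W. Zhang, X. Zhu, \emph{Isolation of the cuspidal spectrum, with application to the Gan--Gross--Prasad conjecture}, Ann. of Math. 194 (2021).
\bibitem[BK]{BK} C. Bushnell, P. Kutzko, \emph{The admissible dual of $\GL(N)$ via compact open subgroups}, Ann. of Math. Stud. 129 (1993).
\bibitem[Ca]{Ca} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).
\bibitem[CS]{CS} A. Caraiani, P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).
\bibitem[D1]{D1} P. Daniels, P. van Hoften, D. Kim, M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties}, arXiv:2408.01348.
\bibitem[D2]{D2} P. Daniels, P. van Hoften, D. Kim, M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.
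\bibitem[DZ]{DZ} D. Disegni, W. Zhang, \emph{Gan--Gross--Prasad cycles and derivatives of $p$-adic $L$-functions}, arXiv:2410.08401.
\bibitem[FS]{FS} L. Fargues, P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[Fu]{Fu} K. Fujiwara, \emph{Rigid geometry, Lefschetz--Verdier trace formula and Deligne's conjecture}, Invent. Math. 127 (1997).
\bibitem[GGP]{GGP} W. T. Gan, B. Gross, D. Prasad, \emph{Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque 346 (2012).
\bibitem[GL]{GL} I. Gleason, J. Louren\c co, \emph{On the connectedness of $p$-adic period domains}, preprint (2022).
\bibitem[GZ]{GZ} B. Gross, D. Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. 84 (1986).
\bibitem[HD]{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.
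\bibitem[HI]{HI} L. Hamann, N. Imai, \emph{Dualizing complexes on the moduli of parabolic bundles}, preprint (2024).
\bibitem[HKW]{HKW} D. Hansen, T. Kaletha, J. Weinstein, \emph{On the Kottwitz conjecture for local shtuka spaces}, Forum Math. Pi 10 (2022).
\bibitem[HT]{HT} M. Harris, R. Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Stud. 151 (2001).
\bibitem[KMSW]{KMSW} T. Kaletha, A. M\'inguez, S. W. Shin, P.-J. White, \emph{Endoscopic classification of representations: inner forms of unitary groups}, arXiv:1409.3731.
\bibitem[Ki]{Ki} D. Kim, \emph{Uniqueness and functoriality of Igusa stacks}, arXiv:2504.15542.
\bibitem[LL]{LL} C. Li, Y. Liu, \emph{Chow groups and $L$-derivatives of automorphic motives for unitary groups}, Ann. of Math. 194 (2021).
\bibitem[MSY]{MSY} A. Mihatsch, S. Sankaran, T. Yang, \emph{Gaussian test functions and Jacquet--Rallis transfer}, preprint.
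\bibitem[MZ]{MZ} A. Mihatsch, W. Zhang, \emph{On the arithmetic fundamental lemma conjecture over a general $p$-adic field}, arXiv:2104.02779.
\bibitem[Mo]{Mo} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).
\bibitem[Q]{Q} C. Qiu, \emph{Periods of diagonal Green currents and derivatives of Jacquet--Rallis orbital integrals}, arXiv:2612.07621.
\bibitem[Ra]{Ra} D. Ramakrishnan, \emph{A theorem on $\GL(n)$ \`a la Tchebotarev}, preprint (2018).
\bibitem[RSZ]{RSZ} M. Rapoport, B. Smithling, W. Zhang, \emph{Arithmetic diagonal cycles on unitary Shimura varieties}, Compos. Math. 156 (2020).
\bibitem[Sh]{Sh} S. W. Shin, \emph{A stable trace formula for Igusa varieties}, J. Inst. Math. Jussieu 9 (2010).
\bibitem[TY]{TY} R. Taylor, T. Yoshida, \emph{Compatibility of local and global Langlands correspondences}, J. Amer. Math. Soc. 20 (2007).
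\bibitem[YZZ]{YZZ} X. Yuan, S. Zhang, W. Zhang, \emph{The Gross--Zagier formula on Shimura curves}, Ann. of Math. Stud. 184 (2013).
\bibitem[Yu]{Yu} Z. Yun, \emph{The fundamental lemma of Jacquet and Rallis}, with an appendix by J. Gordon, Duke Math. J. 156 (2011).
\bibitem[ZZ]{ZZ} I. Zachos, Z. Zhao, \emph{Semi-stable and splitting models for unitary Shimura varieties over ramified places. II}, preprint (2024).
\bibitem[Z1]{Z1} W. Zhang, \emph{On arithmetic fundamental lemmas}, Invent. Math. 188 (2012).
\bibitem[Z2]{Z2} W. Zhang, \emph{Fourier transform and the global Gan--Gross--Prasad conjecture for unitary groups}, Ann. of Math. 180 (2014).
\bibitem[Z3]{Z3} W. Zhang, \emph{Automorphic period and the central value of Rankin--Selberg $L$-function}, J. Amer. Math. Soc. 27 (2014).
\bibitem[Z4]{Z4} W. Zhang, \emph{Weil representation and arithmetic fundamental lemma}, Ann. of Math. 193 (2021).
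\end{thebibliography}
\end{document}
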